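\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\hd}[1]{\bigskip\bigskip\centerline{\bf #1}\bigskip}
\newcommand{\pt}[1]{\medskip\noindent{\bf #1}}

\title{Filtrations on Griffiths Groups and Fields of Definition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the fields over which a given step of the filtration of Green--Griffiths and M.~Saito can be nonzero modulo algebraic equivalence. The $r$-th graded piece of the Griffiths group is nonzero for some smooth projective variety defined over $K\subset\C$ if and only if $K$ has transcendence degree at least $r-1$. For $r\ge2$ it can then have infinite rank. In particular, Nori's phenomenon (cycles with zero Abel--Jacobi invariant which have infinite order modulo algebraic equivalence) occurs already over $\Q(t)$. The nonvanishing holds for all realizations and modulo any prescribed step of Nori's filtration. It also holds in positive characteristic, with $r$ in place of $r-1$. No conjecture is assumed. The main tool is a connectivity theorem which reaches the dimension of the parameter space.
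\end{abstract}

\maketitle

\hd{Introduction}

\noindent
Let $X$ be a smooth projective complex variety. All Chow groups in this paper have rational coefficients. Spreading cycles out over a number field gives a filtration $F_H$ on $\CH^p(X)$ by means of mixed Hodge theory, and a filtration $F_l$ by means of $l$-adic cohomology, see (1.2) and [14], [20], [27], [28]. Both are candidates for the filtration of Bloch and Beilinson. Beilinson's conjectures predict that the $r$-th step of the latter vanishes over fields of transcendence degree $<r-1$ over $\Q$, and over fields of transcendence degree $<r$ over a finite field [4], [21].

The sharpness of this bound has been studied by Nori and Schoen [31], Rosenschon--Saito [25], Green--Griffiths--Paranjape [15], M.~Saito [28] and Kerr [22]. Their basic examples are zero-cycles of degree zero, which are algebraically equivalent to zero. Saito treats all codimensions, but for varieties over number fields. On such a variety every cycle is algebraically equivalent to one defined over $\overline\Q$, so the steps $r\ge2$ are invisible in the Griffiths group $\Griff^p(X)$ of homologically trivial cycles modulo algebraic equivalence.

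It was Nori [24] who discovered that the Abel--Jacobi kernel can have nonzero image in $\Griff^p(X)$. Further examples and variants are due to Albano--Collino [1], Fakhruddin [13], S.~Saito [29], Ikeda [18] and Voisin [35]. These concern very general members of large families. A class in the $r$-th step is detected there by a cohomological or infinitesimal invariant of degree $r$ on the parameter space, and this requires at least $r$ parameters. As far as we know, the expected value $r-1$ has been reached for Griffiths groups only when $r=1$, see e.g.\ [7], [30]. (The examples of Totaro [34] over $\Q$ are torsion.) We show that it is reached for every $r$.

\pt{0.1.~Theorem.} {\it Let $K$ be a subfield of $\C$, and $r\ge1$. The following are equivalent.

{\rm (a)} The transcendence degree of $K$ over $\Q$ is at least $r-1$.

{\rm (b)} $\Gr^r_{F_H}\Griff^p(X_\C)\ne0$ for some smooth projective $K$-variety $X$ and some $p$.

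\noindent
If they hold and $r\ge2$, then $X$ and $p$ can be chosen so that this space is infinite dimensional.}

\medskip
For $r=2$ we obtain a variety over $\Q(t)$ whose Abel--Jacobi kernel has infinite rank modulo algebraic equivalence. According to Beilinson's conjecture, the kernel itself is zero over $\overline\Q$.

The implication (b) $\Rightarrow$ (a) is easy, see (1.4). The converse is a special case of the next theorem. In it $A_0\subset A_1\subset\cdots$ is Nori's filtration, whose first term is the group of algebraically trivial cycles, see (1.3).

\pt{0.2.~Theorem.} {\it Let $k_0$ be a prime field, $l$ a prime invertible in $k_0$, and $r\ge1$, $m\ge0$ integers. Put $d=r-1$ if $k_0=\Q$, and $d=r$ otherwise. Let $K=k_0(t_1,\dots,t_d)$. There exist a smooth projective $K$-variety $X$ and a cycle $z\in\CH^p(X)$, which is an exterior product of $r$ homologically trivial cycles, with the following property. For every algebraically closed field $\Omega\supset K$, the image of $z$ in
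$$\Gr^r_F\bigl(\CH^p(X_\Omega)/A_m\bigr)$$
is nonzero, where $F=F_l$, or $F=F_H$ and $\Omega=\C$. If $d\ge1$, this space is infinite dimensional.}

\medskip
In particular, $z$ has infinite order modulo algebraic equivalence, a statement which involves no filtration. The difficulty is that an algebraic equivalence may use any curve over any extension of $K$. Nori's connectivity theorem controls all of these at once, but only in degrees which are small compared with the number of parameters. We replace it by the following.

\pt{0.3.~Theorem.} {\it Let $Y_1,\dots,Y_d$ be smooth connected curves over an algebraically closed field in which $l$ is invertible. Let $\pi_j:\cE_j\to Y_j$ be elliptic curves with nonconstant $j$-invariant, and put $N_j=\Sym^{w_j}R^1\pi_{j*}\Q_l$. Let $B=\prod Y_j$ and $N=N_1\boxtimes\dots\boxtimes N_d$. Assume that, for some integer $n\ge0$,
$$w_j>n+\sum_{i>j}(w_i+1)\qquad(1\le j\le d).\leqno(0.3.1)$$
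Let $g:S\to B$ be a smooth morphism of varieties.

{\rm (i)} If $\pi:\cZ\to S$ is smooth projective and $b\le n$, then $H^i(S,R^b\pi_*\Q_l\otimes g^*N)=0$ for $i<d$.

{\rm (ii)} If $S$ is nonempty, then $H^d(B,N)\to H^d(S,g^*N)$ is injective.}

\medskip
The proof iterates the monodromy argument of Griffiths [16], using the bound on Jordan blocks in the local monodromy theorem. The factors of $z$ are graphs of the inclusions of fibers in Kuga--Sato varieties. At points with complex multiplication these are the cycles of Bertolini--Darmon--Prasanna [5]. Infinite rank comes from isogenies, following an idea of Nori [23] (see also [30]).

In characteristic zero one factor has to be specialized to $\Q$. For $F_l$ we use the argument of Terasoma [33] and Serre [32], as in [15], [28]. For $F_H$ we use instead the method of $G$-functions of Bombieri [8] and Andr\'e [2]. See Baldi--Binyamini--Urbanik [3] for general results on algebraic points which are Hodge generic.

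We do not prove that the filtrations are separated, nor Saito's conjecture [28, 0.2] on arbitrary varieties over number fields. Our varieties are special, and their dimension grows exponentially with $r$.

\hd{1. Filtrations and algebraic equivalence}

\noindent{\bf 1.1.~Realizations.}
Let $k$ be a finite extension of $k_0$, and $S$ a smooth $k$-variety. We treat two cases together.

In the {\it Hodge case}, $k$ is a subfield of $\C$, and $D(S)$ is the bounded derived category of mixed Hodge modules on $S\otimes_k\C$, see [26]. A {\it smooth sheaf} is an admissible variation of mixed $\Q$-Hodge structure.

In the {\it $l$-adic case}, $D(S)$ is the bounded constructible derived category of $\Q_l$-sheaves on $S$, see [6]. Its morphisms compute continuous \'etale cohomology [20]. A smooth sheaf is a lisse $\Q_l$-sheaf.

Smooth sheaves are placed in degree $0$, and the constant sheaf is written $\one$. Let $a:S\to\Spec k$ be the structure morphism. For a smooth sheaf $V$, we write $H^i(S,V)$ for the cohomology objects of $a_*V$. They are the geometric cohomology groups, with their mixed Hodge structure or Galois action. We put
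$$H^i_\cD(S,V)=\Hom_{D(S)}(\one,V[i])=\Hom_{D(\Spec k)}(\one,a_*V[i]).$$
An element of this group has a {\it geometric class} in $H^i(S,V)$. If $H^i(S,V)=0$ for $i<d$, then
$$H^i_\cD(S,V)=0\quad(i<d),\qquad H^d_\cD(S,V)=\Hom(\one,H^d(S,V)).\leqno(1.1.1)$$

For a smooth projective morphism $f:\cX\to S$, the hard Lefschetz theorem gives, by [10], an isomorphism
$$f_*\one\simeq\bigoplus_iR^if_*\one[-i]\quad\text{in }D(S)\leqno(1.1.2)$$
inducing the identity on cohomology sheaves. A cycle $\zeta\in\CH^p(\cX)$ has a class $cl(\zeta):\one\to f_*\one(p)[2p]$. This is compatible with pull-backs and exterior products. It is also compatible with correspondences over $S$, which act by morphisms in $D(S)$. See [20], [27].

\pt{1.2.~The filtrations $F_H$ and $F_l$.}
We say that $cl(\zeta)$ has {\it Leray level} $\ge r$ if it factors through $(\tau_{\le2p-r}f_*\one)(p)[2p]$. By (1.1.2), the graded pieces of this filtration on $\Hom(\one,f_*\one(p)[2p])$ are the groups $H^r_\cD(S,R^{2p-r}f_*\one(p))$.

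Let $X$ be smooth projective over an algebraically closed field $\Omega$, with $\Omega=\C$ in the Hodge case. A {\it model} of $X$ consists of a finite extension $k\subset\Omega$ of $k_0$, a smooth geometrically connected $k$-variety $S$, a $k$-embedding $k(S)\subset\Omega$, and a smooth projective $f:\cX\to S$ with $\cX_\Omega=X$. Any finite set of cycles, and of relations between them, extends to some model.

A cycle belongs to $F^r\CH^p(X)$ if it extends to a cycle of Leray level $\ge r$ on some model. This defines $F=F_H$ in the Hodge case and $F=F_l$ in the $l$-adic case. The group $F^1$ consists of the homologically trivial cycles, and an exterior product of $r$ such cycles lies in $F^r$. The group $F_H^2$ lies in the Abel--Jacobi kernel. Quotients are given the quotient filtration.

\pt{1.3.~Nori's filtration.}
The subspace $A_m\subset\CH^p(X)$ is spanned by the cycles $\Gamma_*y$, where $Z$ is a smooth projective connected $\Omega$-variety, $y$ is a homologically trivial cycle of dimension $m$ on $Z$, and $\Gamma\in\CH^{p+m}(Z\times X)$, see [24]. Thus $A_0$ is the space of algebraically trivial cycles, and $\Griff^p(X)=F^1\CH^p(X)/A_0$.

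The following is a variant of the estimate in [14], [28, 2.5].

\pt{1.4.~Proposition.} {\it If $X$ is defined over a subfield of $\C$ of transcendence degree $d$, then $\Gr^r_{F_H}\Griff^p(X_\C)=0$ for $r>d+1$.}

\medskip\noindent{\it Proof.}
We may assume that the subfield $K$ is finitely generated. Let $\zeta\in F_H^r\CH^p(X_\C)$. Extend it to a cycle of Leray level $\ge r$ on a model over $S$, where $k(S)\supset K$ and the generic fiber is $X_{k(S)}$. Replace $K$ by its algebraic closure in $k(S)$. After shrinking $S$, we have a smooth morphism $S\to B$ with $k(B)=K$, whose generic fiber $S_K$ is geometrically irreducible.

Choose a closed point $x$ of $S_K$, and a $K$-embedding of its residue field in $\C$. The fiber $\zeta'$ of the extended cycle at $x$ is algebraically equivalent to $\zeta$, since both belong to a family parametrized by $S_K\otimes_K\C$. Let $T$ be a smooth affine dense open subset of the closure of $x$ in $S$. Then $\zeta'$ extends over $T$ with Leray level $\ge r$.

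We have $\dim T=d$, and mixed Hodge structures have no extensions of degree $\ge2$. So Artin's vanishing theorem gives $H^i_\cD(T,V)=0$ for $i>d+1$ and every smooth sheaf $V$. Hence the class of $\zeta'$ over $T$ is zero, and $\zeta'\in F_H^{r+1}$. \qed

\pt{1.5.~Lemma.} {\it Let $f:\cX\to S$ be a model, $V$ a smooth sheaf on $S$, and $\phi:f_*\one(p)[2p]\to V[r]$ a morphism. Assume that
$$H^i_\cD(S,R^b\pi_*\one(m)\otimes V)=0\qquad(i<r,\ b\le2m+r)\leqno(1.5.1)$$
for every smooth projective $\pi:\cZ\to S$. Then $\phi\circ cl(\zeta)=0$ in each of the following cases.

{\rm (a)} $cl(\zeta)$ has Leray level $\ge r+1$.

{\rm (b)} $\zeta=\Gamma_*y$, where $\pi:\cZ\to S$ is smooth projective of relative dimension $e$, the cycle $y\in\CH^{e-m}(\cZ)$ is homologically trivial on the fibers, and $\Gamma\in\CH^{p+m}(\cZ\times_S\cX)$.}

\medskip\noindent{\it Proof.}
In case (a) the composition factors through a morphism from a complex in degrees $\le-r-1$ to $V[r]$. Such a morphism is zero.

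In case (b), write
$$\pi_*\one(e-m)[2e-2m]\simeq\bigoplus_sL_s[s],\qquad L_s=(R^{2m+s}\pi_*\one(m))^\vee,$$
using (1.1.2) and Poincar\'e duality. Then $\phi\circ cl(\zeta)=\sum_s\gamma_s\circ y_s$, where
$$y_s\in H^s_\cD(S,L_s),\qquad\gamma_s\in\Hom(L_s[s],V[r])=H^{r-s}_\cD(S,L_s^\vee\otimes V)$$
are the components of $cl(y)$ and of $\phi\circ\Gamma_*$. For degree reasons, $y_s=0$ if $s<0$, and $\gamma_s=0$ if $s>r$. We have $y_0=0$ by the hypothesis on $y$. Finally, $\gamma_s=0$ for $1\le s\le r$ by (1.5.1). \qed

\hd{2. Proof of Theorem (0.3)}

\noindent{\bf 2.1.~Local monodromy.}
Let $K$ be a field with a discrete valuation $v$ of residue characteristic $\ne l$. Let $Q$ be an $l$-adic representation of its absolute Galois group on which inertia acts quasi-unipotently. We define the {\it exponent} of $Q$ at $v$ to be the least $e\ge0$ such that $(\sigma-1)^{e+1}=0$ on $Q$ for all $\sigma$ in some open subgroup of the inertia group. It does not increase on passing to subquotients, to the dual, or to the tensor product with an unramified representation. We use the local monodromy theorem in the following form [19, \S2].

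\medskip\noindent
(2.1.1)\quad {\it If $Z$ is a smooth $K$-variety, then $H^i(Z_{\overline K},\Q_l)$ has exponent $\le i$ at $v$.}

\medskip\noindent
Here $Z$ need not be proper. (By de Jong's alterations one reduces to the open part of a strictly semistable pair. Inertia then acts trivially on the sheaves of nearby cycles, and their spectral sequence has $i+1$ terms in degree $i$.)

Let $\pi:\cE\to Y$ be an elliptic curve with nonconstant $j$-invariant over a smooth connected curve, the ground field being algebraically closed. Its monodromy is Zariski dense in $SL_2$ by Igusa's theorem [17]. So $\Sym^wR^1\pi_*\Q_l$ is irreducible on every nonempty open subset of $Y$. The $j$-invariant has a pole at some point of the compactification of $Y$; in particular $Y$ is affine. By the theory of the Tate curve, $\Sym^wR^1\pi_*\Q_l$ has exponent exactly $w$ at that point.

\pt{2.2.~Proof of (0.3).}
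We prove (i) and (ii) together by induction on $d$, for all algebraically closed ground fields. The case $d=0$ is trivial. Let $d\ge1$, and assume $S$ nonempty. We omit pull-backs from the notation, and put
$$B'=\prod_{j\ge2}Y_j,\qquad N'=N_2\boxtimes\dots\boxtimes N_d,\qquad L=R^b\pi_*\Q_l.$$
Let $g_1:S\to Y_1$ be the first component of $g$. Its geometric fibers are smooth over the corresponding base changes of $B'$, so the inductive hypothesis applies to them.

By generic base change [12], there is a nonempty open $U\subset g_1(S)$ on which the sheaves
$$\mathcal R^q=R^qg_{1*}(L\otimes N')$$
are smooth. Their stalks at the geometric generic point $\bar\eta$ are $H^q(S_{\bar\eta},L\otimes N')$. By induction, $\mathcal R^q=0$ on $U$ for $q<d-1$. We claim that
$$H^0(U,N_1\otimes Q)=0\quad\text{for every smooth subquotient $Q$ of }\mathcal R^{d-1}|_U.\leqno(2.2.1)$$

Let $Z$ be the fiber product over $S$ of $\cZ$ and of $w_j$ copies of $\cE_j\times_{Y_j}S$ for each $j\ge2$. Its fiber $Z_\eta$ over the generic point of $Y_1$ is smooth. By the K\"unneth formula and the degeneration of the Leray spectral sequence for $Z_{\bar\eta}\to S_{\bar\eta}$, the stalk $\mathcal R^{d-1}_{\bar\eta}$ is a subquotient of $H^i(Z_{\bar\eta},\Q_l)$, where
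$$i=d-1+b+\sum_{j\ge2}w_j\le n+\sum_{j\ge2}(w_j+1)<w_1.$$
By (2.1.1), $Q$ has exponent $<w_1$ at every point of the compactification of $Y_1$. A nonzero section of $N_1\otimes Q$ would embed the irreducible sheaf $N_1^\vee$ in $Q$. But $N_1^\vee$ has exponent $w_1$ at some point. This proves (2.2.1).

Let $S_U=g_1^{-1}(U)$. The Leray spectral sequence
$$H^a(U,N_1\otimes\mathcal R^q)\Rightarrow H^{a+q}(S_U,L\otimes N)\leqno(2.2.2)$$
now gives $H^i(S_U,L\otimes N)=0$ for $i<d$. The complement of $S_U$ is a disjoint union of finitely many smooth fibers $S_y$. So we have the exact Gysin sequence
$$\bigoplus_yN_{1,y}\otimes H^{i-2}(S_y,L\otimes N')(-1)\to H^i(S,L\otimes N)\to H^i(S_U,L\otimes N).$$
For $i<d$ the first term vanishes by induction. This proves (i).

For (ii), take $\cZ=S$ and $L=\Q_l$. The cohomology of each $N_j$ is concentrated in degree $1$. Hence
$$H^d(B,N)=H^1(Y_1,N_1)\otimes H',\qquad H'=H^{d-1}(B',N').$$
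By induction, the constant sheaf $H'$ on $U$ injects into $\mathcal R^{d-1}$. By the functoriality of (2.2.2) for $S_U\to U\times B'$, the pull-back from $B$ to $S_U$ is the composition
$$H^1(Y_1,N_1)\otimes H'\to H^1(U,N_1\otimes H')\to H^1(U,N_1\otimes\mathcal R^{d-1})\to H^d(S_U,N).$$
The first map is injective, being restriction in degree $1$. The second is injective by (2.2.1) for $Q=\mathcal R^{d-1}/H'$. The third is injective because $U$ is an affine curve, so that (2.2.2) has only two columns. This proves (ii). \qed

\hd{3. Cycles attached to Kuga--Sato varieties}

\noindent{\bf 3.1.~Graphs.}
Let $Y$ be the modular curve $Y_1(5)$ over $k_0$, or $Y_1(7)$ if the characteristic is $5$. It is an open subset of the projective line. Let $\pi:\cE\to Y$ be the universal elliptic curve. Fix
$$w=12h-2,\qquad h\ge1.$$
Let $\pi_w:\cE^w\to Y$ be the $w$-th fiber power. It has a smooth projective compactification $M$ over $k_0$, see [11] and the appendix of [5]. Put
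$$N=\Sym^wR^1\pi_*\one,\qquad W=\operatorname{Im}\bigl(H^1_c(Y,N)\to H^1(Y,N)\bigr),\qquad V=N\otimes W^\vee.$$

We recall the Eichler--Shimura theory over $\C$, see [11], [36]. Modular forms of weight $w+2$ are the sections of $F^wN\otimes\Omega^1_Y$ with logarithmic poles at the cusps, and they inject into $H^1(Y,N)\otimes\C$. The Hodge structure $W$ has only the types $(w+1,0)$ and $(0,w+1)$, and the first of these parts is the space of cusp forms. The same holds for other congruence subgroups. In particular, the cusp form $\Delta^h$ of level one gives a nonzero element of $W_\C$.

The group $\{\pm1\}^w\rtimes\mathfrak S_w$ acts on $\cE^w$. Let $\epsilon$ be the projector attached to the character which is the product on $\{\pm1\}^w$ and the sign on $\mathfrak S_w$. Then $\epsilon\,\pi_{w*}\one=N[-w]$. The kernel of $H^1_c(Y,N)\to W$ has weight $0$. So the map
$$H^1_c(Y,N)=\epsilon H^{w+1}_c(\cE^w)\to H^{w+1}(M)$$
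factors through a morphism $\iota:W\to H^{w+1}(M)$. Its composition with restriction to $\cE^w$ is the inclusion of $W$ in $H^1(Y,N)=\epsilon H^{w+1}(\cE^w)$.

Consider $f:\cX=\cE^w\times_{k_0}M\to Y$. The projector $\epsilon$, a decomposition (1.1.2) for $M$, and the transpose of $\iota$ give a morphism
$$\phi:f_*\one(w+1)[2w+2]\to N\otimes H^{w+1}(M)(w+1)[1]\to V[1].$$

Let $Y'\to Y$ be a geometrically connected finite \'etale covering. Let $u:\cE^w_{Y'}\to\cE^w\subset M$ be a $k_0$-morphism commuting with the group action. Applying $\epsilon$ to its graph, we get
$$z_u\in\CH^{w+1}(\cX_{Y'}),\qquad c_u=\phi\circ cl(z_u)\in H^1_\cD(Y',V).$$
The cohomology class of $z_u$ on the fibers is a section of $N\otimes H^{w+2}(M)(w+1)$. It vanishes, because $N$ has no geometric invariants. So $z_u$ is homologically trivial on every fiber. The class of a graph is, up to sign, the pull-back map. Hence the geometric class of $c_u$ is
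$$\pm u^*\in\Hom(W,H^1(Y',N))=H^1(Y',V),\leqno(3.1.1)$$
where $\Hom$ denotes all linear maps. When $Y'=Y$ and $u$ is the identity we write simply $z$ and $c$. The geometric class of $c$ is, up to sign, the inclusion of $W$.

\pt{3.2.~Lemma.} {\it For every $s\ge0$ there are $Y'$ and $u_0,\dots,u_s$ as above such that the geometric classes of $c_{u_0},\dots,c_{u_s}$ are linearly independent. For $s=0$ we may take $Y'=Y$ and $u_0$ the identity.}

\medskip\noindent{\it Proof.}
Choose a prime $q\nmid35l$ which is invertible in $k_0$. Let $Y'$ classify the points of $Y$ together with a cyclic subgroup $C$ of order $q^s$ of the elliptic curve $E$. Let $u_i$ be induced by the isogeny $E\to E/C[q^i]$.

Over $\C$, the map $u_i^*$ sends the class of $\Delta^h(\tau)$ to a nonzero multiple of the class of $\Delta^h(q^i\tau)$. These forms vanish to different orders at infinity, so they are linearly independent. By (3.1.1) this proves the assertion in characteristic zero.

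In positive characteristic, the curves $Y$ and $Y'$ have good reduction together with their cusps, and $N$ is tamely ramified. So the $l$-adic groups $W$ and $H^1(Y',N)$, and the maps $u_i^*$, are identified with those in characteristic zero by specialization [11, \S5]. \qed

\pt{3.3.~$G$-functions.}
In the rest of this section $k_0=\Q$. We use the coordinate $t$ on $Y$ for which $\cE$ is given by
$$y^2+(1-t)xy-ty=x^3-tx^2,\qquad j=\frac{(t^4-12t^3+14t^2+12t+1)^3}{t^5(t^2-11t-1)}.\leqno(3.3.1)$$
The point $t=0$ is a cusp with unipotent monodromy.

A series $\sum a_it^i\in\Q[[t]]$ is a $G$-function if it satisfies a linear differential equation over $\Q(t)$, and both $|a_i|$ and the common denominator of $a_0,\dots,a_i$ grow at most exponentially. The $G$-functions form a ring stable under derivation. We need the following theorem of Galochkin and the Chudnovskys [9, Theorem~I], see also [2], [8].

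\medskip\noindent
(3.3.2)\quad {\it If finitely many $G$-functions are linearly independent over $\Q(t)$, then their values at $1/b$ are linearly independent over $\Q$ for every sufficiently large integer $b$.}

\medskip\noindent
In [9] the functions are assumed to satisfy a first order system and to be independent together with $1$. To reduce to that case, complete them to a basis, consisting of $G$-functions, of the $\Q(t)$-span of their derivatives. Then multiply the basis by $(1-at)^{1/2}$, where the integer $a$ is chosen so that $(1-at)^{-1/2}$ is not in this finite dimensional span.

\pt{3.4.~Proposition.} {\it In the Hodge case, the restriction $c(t_0)\in H^1_\cD(\Spec\Q,V_{t_0})$ of $c$ to $t_0=1/b$ is nonzero for every sufficiently large integer $b$.}

\medskip\noindent{\it Proof.}
The class $c$ is an extension of admissible variations
$$0\to N\to\cT\to W\to0,$$
and we must show that $\cT_{t_0}$ does not split.

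Let $\eta$ be the section of $F^wN\otimes\Omega^1_Y$ corresponding to $\Delta^h$ under the Kodaira--Spencer isomorphism. It is algebraic and defined over $\Q$. Let $\omega\in F^{w+1}W_\C$ be its class. Since $F^{w+1}N=0$, the element $\omega$ lifts uniquely to a section $\tilde\omega$ of $F^{w+1}\cT$. By admissibility it extends to the canonical extension at the cusps. By transversality, $\nabla\tilde\omega$ is therefore a modular form of weight $w+2$. Its class is $\pm\omega$ by (3.1.1), so $\nabla\tilde\omega=\pm\eta$. Changing the sign of $c$ if necessary, we may assume $\nabla\tilde\omega=\eta$.

\smallskip
{\it Step 1. A solution by $G$-functions.}
Choose an algebraic frame over $\Q$ of the canonical extension of the relative de Rham cohomology $H^1_{dR}(\cE/Y)$ in a Zariski neighborhood of $t=0$. It induces a frame of $N$. In this frame $\nabla$ has a fundamental matrix $U(t)t^R$, where $R$ is a nilpotent rational matrix and $U(0)=1$. The entries of $U$ and $U^{-1}$ are $G$-functions, because the equation is of Picard--Fuchs type [2, Ch.~V, Appendix]. As $\eta$ is cuspidal, we can write $U^{-1}\eta=\sum_{i\ge1}b_it^i\,dt/t$. Then
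$$\nu(t)=U(t)\sum_{i\ge1}(i-R)^{-1}b_it^i$$
satisfies $\nabla\nu=\eta$. Its components are $G$-functions, since $R^{w+1}=0$ and the least common multiple of $1,\dots,i$ grows exponentially.

\smallskip
{\it Step 2. Independence of the invariants of $\nu$.}
Let $J_1,\dots,J_\mu$ be linearly independent $SL_2$-invariant polynomials on $\Sym^w\Q^2$, all homogeneous of the same degree. A change of basis in $GL_2(\C)$ multiplies them by a common nonzero factor. So the linear relations between their values on a vector of $N_t\otimes\C$ do not depend on the basis of $H^1(\cE_t,\C)$ used to compute them. Using the frame of Step 1, we get $G$-functions $J_i(\nu(t))$. We claim that they are linearly independent over $\C(t)$.

Let $t_1$ be a general point near $0$. Evaluation at $t_1$ identifies the germs of solutions of $\nabla\nu=\eta$ with $N_{t_1}\otimes\C$. The fundamental group of $Y(\C)$ acts on this space by affine transformations. Let $G$ be the Zariski closure of its image. The linear part of $G$ is the image of $SL_2$, which acts irreducibly. So $G$ contains either all translations or only the trivial one. In the second case $G$ would be reductive and would have a fixed point. This would be a global solution, contradicting $\omega\ne0$. Thus the values at $t_1$ of the branches of $\nu$ are Zariski dense.

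A relation $\sum a_i(t)J_i(\nu(t))=0$ with $a_i\in\C(t)$ persists under analytic continuation. It gives $\sum a_i(t_1)J_i=0$ for general $t_1$, and hence $a_i=0$. This proves the claim.

\smallskip
{\it Step 3. Consequence of a splitting.}
The classes in $W$ restrict to zero on a small punctured disk around $t=0$. So on this disk the extension of $\Q$-local systems has a splitting $\sigma:W\to\cT$. The section $\tilde\omega-\nu-\sigma(\omega)$ of $N_\C$ is horizontal and single valued. It therefore equals $\beta_0e$, where $\beta_0\in\C$ and $e$ is a rational generator of the line of local invariants of $N$.

The space of cusp forms of weight $12h$ for $SL_2(\Z)$ has dimension $h$. So $\omega$ lies in the complexification of a rational subspace of $W$ of dimension $2h$. Write $\omega=\sum_{i=1}^{2h}\beta_i\omega_i$ with $\beta_i\in\C$ and $\omega_i\in W$.

Suppose that $t_0$ is in the disk, and that $\sigma':W\to\cT_{t_0}$ is a splitting of mixed Hodge structures. It preserves $F^{w+1}$, so $\sigma'(\omega)=\tilde\omega(t_0)$. Hence
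$$\nu(t_0)=(\sigma'-\sigma)(\omega)-\beta_0e.$$
The map $\sigma'-\sigma:W\to N_{t_0}$ is rational. Consequently, in a basis coming from $H^1(\cE_{t_0},\Q)$, all coordinates of $\nu(t_0)$ are $\Q$-linear combinations of the $2h+1$ numbers $\beta_0,\dots,\beta_{2h}$.

\smallskip
{\it Step 4. Counting.}
The ring of invariants of binary forms of degree $w$ has dimension $w-2$. Choose $w-2$ algebraically independent homogeneous invariants over $\Q$, of a common degree $\delta$. Let the $J_i$ be the monomials of degree $D$ in them. Since $w-3=12h-5>2h$, we can fix $D$ so that
$$\mu=\binom{D+w-3}{w-3}>\binom{\delta D+2h}{2h}.$$
The right-hand side is the number of monomials of degree $\delta D$ in $\beta_0,\dots,\beta_{2h}$. If $\cT_{t_0}$ splits, Step 3 shows that the numbers $J_i(\nu(t_0))$ are linearly dependent over $\Q$. By Step 2 and (3.3.2), this is impossible for $t_0=1/b$ with $b$ large. \qed

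\pt{3.5.~Proposition.} {\it Let $v\ne l$ be a prime. There is $t_0\in Y(\Q)$ with the following properties, for every number field $k$.

{\rm (i)} In both the Hodge case and the $l$-adic case, $N_{t_0}$ is a simple object over $k$, and $c(t_0)\ne0$ in $H^1_\cD(\Spec k,V_{t_0})$.

{\rm (ii)} In the $l$-adic case, $N_{t_0}$ has exponent $w$ at the places above $v$.}

\medskip\noindent{\it Proof.}
The $l$-adic class $c$ is nonzero by (3.2). It corresponds to a nonsplit extension $\cT$ of $W$ by $N$ on $Y$. By Terasoma [33] and Serre [32, 10.6], there is a thin subset of $Y(\Q)$ outside of which the Galois group of $\Q$ at $t_0$ has the same image in $GL(\cT_{t_0})$ as $\pi_1(Y)$. By Hilbert's irreducibility theorem we can choose $t_0=1/b$ outside this set, with $b$ divisible by $v$ and so large that (3.4) applies.

Then $\cT_{t_0}$ does not split over $\Q$. By restriction and corestriction, it does not split over $k$. The Zariski closure of the image of the Galois group of $k$ in $GL(N_{t_0})$ contains the image of the connected group $SL_2$. So $N_{t_0}$ is irreducible. By (3.3.1), $j(t_0)$ has negative valuation at $v$, which gives (ii). It also shows that $\cE_{t_0}$ has no complex multiplication, so that the Hodge structure $N_{t_0}$ is simple. Together with (3.4), this gives (i) in the Hodge case. \qed

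\hd{4. Proof of Theorems (0.1) and (0.2)}

\noindent{\bf 4.1.~The variety and the cycles.}
Let $r,m,d$ be as in (0.2), and put $n=2m+r$. Choose successively positive integers $w_d,\dots,w_1$, congruent to $10$ modulo $12$, which satisfy (0.3.1). Put
$$e=n+\sum_{j=1}^d(w_j+1).$$
Let $\cX_j,N_j,W_j,V_j,\phi_j,z_j,c_j$ be the objects of (3.1) for $w=w_j$.

Fix $s\ge0$, with $s=0$ if $d=0$. Let $Y_j=Y$ for $1\le j<d$. If $d\ge1$, let $Y_d$ be the covering given by (3.2) for $w=w_d$. Write $z_d^{(i)}$ and $c_d^{(i)}$, for $0\le i\le s$, for the corresponding cycles and classes. Put
$$B=\prod_{j=1}^dY_j,\qquad N=N_1\boxtimes\dots\boxtimes N_d,\qquad W'=\bigotimes_{j=1}^dW_j,\qquad V'=N\otimes W'^\vee,$$
$$\gamma^{(i)}=c_1\times\dots\times c_{d-1}\times c_d^{(i)}\in H^d_\cD(B,V').$$
For $d=0$ this means $B=\Spec\Q$ and $\gamma^{(0)}=1$. By (3.2) and the K\"unneth formula, the geometric classes of the $\gamma^{(i)}$ are linearly independent.

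In positive characteristic, let $\cX\to B$ be the product of the families $\cX_j\times_YY_j$, and put
$$V=V',\qquad z^{(i)}=z_1\times\dots\times z_{d-1}\times z_d^{(i)},\qquad\xi^{(i)}=\gamma^{(i)}.$$

In characteristic zero we add one more factor. Choose $w_0\ge4e+2$, congruent to $10$ modulo $12$. Choose a prime $v\ne l$ at which the $l$-adic representations $W_0,\dots,W_d$ are unramified. Let $t_0$ be given by (3.5) for $w=w_0$ and this $v$. Let $X_0,N_0,V_0,\phi_0,z_0,c_0$ be the fibers at $t_0$ of the objects of (3.1). Let $\cX\to B$ be the product of $X_0$ with the families $\cX_j\times_YY_j$, and put
$$V=V_0\otimes V',\qquad z^{(i)}=z_0\times z_1\times\dots\times z_{d-1}\times z_d^{(i)},\qquad\xi^{(i)}=c_0\times\gamma^{(i)}.$$
For $d=0$ this means $z^{(0)}=z_0$.

In both cases there are $r$ factors. Let $p$ be the sum of the $r$ numbers $w_j+1$. The product of the $\phi_j$ is a morphism $\phi:f_*\one(p)[2p]\to V[r]$, where $f:\cX\to B$, and
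$$\phi\circ cl(z^{(i)})=\pm\xi^{(i)}\in H^r_\cD(B,V).\leqno(4.1.1)$$
For $s=0$ the function field of $B$ is $K=k_0(t_1,\dots,t_d)$. We define $X$ and $z$ to be the generic fibers of $\cX$ and $z^{(0)}$ in this case. For arbitrary $s$, the generic fiber of $\cX$ is the base change of $X$ to a finite extension of $K$.

\pt{4.2.~Lemma.} {\it Assume $k_0=\Q$. Let $Z$ be a smooth variety over a number field $k$, and $i\le e$. If $Q$ is a subquotient of a Tate twist of $W'^\vee\otimes H^i(Z,\one)$, then $\Hom(\one,V_0\otimes Q)=0$.}

\medskip\noindent{\it Proof.}
By (3.5)(i), a nonzero morphism would embed $N_0^\vee$ in $W_0^\vee\otimes Q$.

In the $l$-adic case, $W_0^\vee\otimes Q$ has exponent $\le e$ at the places above $v$, by (2.1.1) and the choice of $v$. But $N_0^\vee$ has exponent $w_0>e$.

In the Hodge case we count the integers $a$ for which the $a$-th graded piece of the Hodge filtration is nonzero. For $H^i(Z,\one)$ they lie in an interval of length $\le e$, and the same is true for $W'^\vee$. So there are at most $2e+1$ of them for $Q$. Since $W_0$ has only two Hodge types, there are at most $4e+2$ for $W_0^\vee\otimes Q$. But there are $w_0+1>4e+2$ for $N_0^\vee$. \qed

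\pt{4.3.~Proposition.} {\it Let $S$ be a nonempty $k$-variety with a smooth morphism to $B\otimes_{k_0}k$. Then $V$ satisfies {\rm (1.5.1)} on $S$, and the images of $\xi^{(0)},\dots,\xi^{(s)}$ in $H^r_\cD(S,V)$ are linearly independent.}

\medskip\noindent{\it Proof.}
Let $L=R^b\pi_*\one(m)$, with $\pi:\cZ\to S$ smooth projective and $b\le n$. We apply (0.3), together with the comparison of \'etale and singular cohomology in the Hodge case. It shows that
$$H^i(S,L\otimes V')=H^i(S,V')=0\qquad(i<d),\leqno(4.3.1)$$
and that the geometric classes of the $\gamma^{(i)}$ remain linearly independent in $H^d(S,V')$. In positive characteristic we have $d=r$ and $V=V'$, so the proposition follows from (1.1.1).

Assume $k_0=\Q$, so that $d=r-1$. By (4.3.1) and (1.1.1), $H^i_\cD(S,L\otimes V)$ vanishes for $i<d$, and
$$H^d_\cD(S,L\otimes V)=\Hom\bigl(\one,V_0\otimes W'^\vee\otimes H^d(S,L\otimes N)\bigr).$$
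As in (2.2), $H^d(S,L\otimes N)$ is a subquotient of a Tate twist of $H^i(Z,\one)$, where $Z$ is a smooth $k$-variety and $i=d+b+\sum_{j\ge1}w_j\le e$. So this group is zero by (4.2). This proves (1.5.1).

By adjunction, the $\gamma^{(i)}$ define a morphism in $D(\Spec k)$, which we complete to a distinguished triangle
$$\one^{\oplus(s+1)}\to a_*V'[d]\to C\to,$$
where $a:S\to\Spec k$. The middle term lies in degrees $\ge0$ by (4.3.1), and the first arrow is injective on $H^0$. So $C$ lies in degrees $\ge0$, and $H^0C$ is a quotient of $W'^\vee\otimes H^d(S,N)$. Tensoring with $V_0$, we get an exact sequence
$$\Hom(\one,V_0\otimes H^0C)\to H^1_\cD(\Spec k,V_0)^{\oplus(s+1)}\to H^{d+1}_\cD(S,V).$$
The first term is zero by (4.2). The second arrow sends $(a_ic_0)_i$ to $\pm\sum a_i\xi^{(i)}$ for any scalars $a_i$. Since $c_0\ne0$ by (3.5), the $\xi^{(i)}$ are linearly independent. \qed

\pt{4.4.~Proof of (0.2) and (0.1).}
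Extend the inclusion $K\subset\Omega$ to the function field of $B$. The $z^{(i)}$ then give elements of $\CH^p(X_\Omega)$. They are exterior products of $r$ homologically trivial cycles, so they lie in $F^r$. Suppose that
$$\sum_ia_iz^{(i)}=\zeta+\sum_\alpha\Gamma_{\alpha*}y_\alpha,\qquad a_i\in\Q,\quad\zeta\in F^{r+1}\CH^p(X_\Omega),\leqno(4.4.1)$$
with $\Gamma_\alpha,y_\alpha$ as in (1.3). Choose a model over $S$, obtained from $\cX$ by a dominant morphism $S\to B$, to which all these varieties and cycles extend. We may assume that (4.4.1) holds over $S$, and that $cl(\zeta)$ has Leray level $\ge r+1$.

We may also assume that $S\to B\otimes_{k_0}k$ is smooth. In characteristic zero it suffices to shrink $S$. In positive characteristic, first adjoin to both function fields the $q$-th roots of the elements of $k_0(B)$, where $q$ is a large power of the characteristic. The extension then becomes separable, and we can shrink $S$. This operation replaces each $Y_j$ by a curve which is universally homeomorphic to it. The $j$-invariants remain nonconstant and \'etale cohomology is unchanged. So (4.3) still holds, with the same proof.

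Now apply $\phi\circ cl$ to (4.4.1). By (4.3) and (1.5), the right-hand side gives zero. By (4.1.1) and the linear independence in (4.3), all the $a_i$ vanish.

Thus $z^{(0)},\dots,z^{(s)}$ are linearly independent in $\Gr^r_F(\CH^p(X_\Omega)/A_m)$. For $s=0$ this is the assertion on $z$. If $d\ge1$, then $s$ is arbitrary, and the space is infinite dimensional. This proves Theorem (0.2).

A field as in (0.1)(a) contains $\Q(t_1,\dots,t_{r-1})$. So Theorem (0.1) follows from (0.2) with $m=0$, together with (1.4). \qed

\pt{4.5.~Remarks.}
(i) Let $\mathcal M$ be any of the categories of realizations in [28, 1.1], and $F_{\mathcal M}$ the associated filtration [27]. Our cycles lie in $F^r_{\mathcal M}$, being products of $r$ homologically trivial cycles. Moreover $F^{r+1}_{\mathcal M}\subset F_H^{r+1}$. So Theorem (0.2) with $\Omega=\C$ holds for every $F_{\mathcal M}$. The upper bound (1.4) is proved only for $F_H$. For the other filtrations, and in positive characteristic, the optimality of $d$ is a prediction of Beilinson's conjectures.

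\smallskip
(ii) In characteristic zero, $z^{(i)}$ is homologically trivial on the total space $\cX$, because $z_0$ is homologically trivial. So these elements of the Griffiths group are not detected by the cohomology class of a spread, nor by the infinitesimal invariants derived from it. For $r\ge2$ they are not detected by the Abel--Jacobi map of $X_\C$ either.

\smallskip
(iii) The proof of (0.3) uses only three properties of $N_j$. It is irreducible, it is a direct factor of the cohomology in degree $w_j$ of a smooth projective family, and it has exponent $w_j$ at some point at infinity. So the theorem holds for other families with maximally unipotent monodromy.

\smallskip
(iv) Nori's examples exist in codimension $3$, whereas (0.3.1) forces a large codimension. We do not know whether $\Gr^2_F\Griff^3$ can be nonzero for a variety defined over a field of transcendence degree one.

\hd{References}

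{\small
\begin{enumerate}
\renewcommand{\labelenumi}{[\arabic{enumi}]}
\item A.~Albano and A.~Collino, On the Griffiths group of the cubic sevenfold, Math. Ann. 299 (1994), 715--726.
\item Y.~Andr\'e, $G$-functions and geometry, Aspects of Math. E13, Vieweg, Braunschweig, 1989.
\item G.~Baldi, G.~Binyamini and D.~Urbanik, Algebraic Hodge generic points are dense, preprint (arXiv:2606.08882).
\item A.~Beilinson, Height pairing between algebraic cycles, Lect. Notes in Math. 1289, Springer, 1987, pp.~1--26.
\item M.~Bertolini, H.~Darmon and K.~Prasanna, Generalized Heegner cycles and $p$-adic Rankin $L$-series (with an appendix by B.~Conrad), Duke Math. J. 162 (2013), 1033--1148.
\item B.~Bhatt and P.~Scholze, The pro-\'etale topology for schemes, Ast\'erisque 369 (2015), 99--201.
\item S.~Bloch, Algebraic cycles and values of $L$-functions, J. Reine Angew. Math. 350 (1984), 94--108.
\item E.~Bombieri, On $G$-functions, in Recent progress in analytic number theory, vol.~2, Academic Press, 1981, pp.~1--67.
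\item D.V.~Chudnovsky and G.V.~Chudnovsky, Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions, Lect. Notes in Math. 1135, Springer, 1985, pp.~9--51.
\item P.~Deligne, Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales, Publ. Math. IHES 35 (1968), 107--126.
\item P.~Deligne, Formes modulaires et repr\'esentations $l$-adiques, S\'eminaire Bourbaki 355 (1968/69).
\item P.~Deligne, Th\'eor\`emes de finitude en cohomologie $l$-adique, in SGA $4\frac12$, Lect. Notes in Math. 569, Springer, 1977.
\item N.~Fakhruddin, Algebraic cycles on generic abelian varieties, Compositio Math. 100 (1996), 101--119.
\item M.~Green and P.~Griffiths, Hodge-theoretic invariants for algebraic cycles, Intern. Math. Res. Notices 2003 (9), 477--510.
\item M.~Green, P.~Griffiths and K.H.~Paranjape, Cycles over fields of transcendence degree one, Michigan Math. J. 52 (2004), 181--187.
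\item P.~Griffiths, On the periods of certain rational integrals I, II, Ann. Math. 90 (1969), 460--541.
\item J.~Igusa, Fibre systems of Jacobian varieties III, Amer. J. Math. 81 (1959), 453--476.
\item A.~Ikeda, Algebraic cycles and infinitesimal invariants on Jacobian varieties, J. Algebraic Geom. 12 (2003), 573--603.
\item L.~Illusie, Grothendieck and vanishing cycles, Ann. Fac. Sci. Toulouse Math. 30 (2021), 83--115.
\item U.~Jannsen, Continuous \'etale cohomology, Math. Ann. 280 (1988), 207--245.
\item U.~Jannsen, Motivic sheaves and filtrations on Chow groups, Proc. Symp. Pure Math. 55 (1994), Part 1, pp.~245--302.
\item M.~Kerr, Exterior products of zero-cycles, J. Reine Angew. Math. 600 (2006), 1--23.
\item M.~Nori, Cycles on the generic abelian threefold, Proc. Indian Acad. Sci. Math. Sci. 99 (1989), 191--196.
\item M.~Nori, Algebraic cycles and Hodge theoretic connectivity, Inv. Math. 111 (1993), 349--373.
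\item A.~Rosenschon and M.~Saito, Cycle map for strictly decomposable cycles, Amer. J. Math. 125 (2003), 773--790.
\item M.~Saito, Mixed Hodge modules, Publ. RIMS 26 (1990), 221--333.
\item M.~Saito, Arithmetic mixed sheaves, Inv. Math. 144 (2001), 533--569.
\item M.~Saito, Filtrations on Chow groups and transcendence degree, preprint (2002); Publ. RIMS 40 (2004).
\item S.~Saito, Higher normal functions and Griffiths groups, J. Algebraic Geom. 11 (2002), 161--201.
\item C.~Schoen, Complex multiplication cycles on elliptic modular threefolds, Duke Math. J. 53 (1986), 771--794.
\item C.~Schoen, Zero cycles modulo rational equivalence for some varieties over fields of transcendence degree one, Proc. Symp. Pure Math. 46 (1987), Part 2, pp.~463--473.
\item J.-P.~Serre, Lectures on the Mordell--Weil theorem, Aspects of Math. E15, Vieweg, Braunschweig, 1989.
\item T.~Terasoma, Complete intersections with middle Picard number $1$ defined over $\Q$, Math. Z. 189 (1985), 289--296.
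\item B.~Totaro, Torsion algebraic cycles and complex cobordism, J. Amer. Math. Soc. 10 (1997), 467--493.
\item C.~Voisin, Infinitesimal invariants for cycles modulo algebraic equivalence and $1$-cycles on Jacobians, Algebr. Geom. 1 (2014), 140--165.
\item S.~Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, Ann. Math. 109 (1979), 415--476.
\end{enumerate}
}

\end{document}
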